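\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\title{A double commutant theorem for the $p$-adic Weil representation}
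\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(G,H)$ be a symplectic--orthogonal or unitary dual pair over a $p$-adic field, and let $\omega$ be its smooth Weil representation. We determine exactly the Bernstein blocks of $G$ on which the completed Hecke algebra of $G$ maps isomorphically onto the algebra of all $H$-endomorphisms of $\omega$. It follows that this double commutant theorem holds on the whole of $\omega$ once the dimension of the space defining $H$ exceeds the dimension $n$ of the space defining $G$ by about $2\sqrt n$. This is far below the stable range, and the bound is essentially optimal. We also classify the irreducible subrepresentations of $\omega$ and prove that its Bernstein components are indecomposable.\blfootnote{MSC2020: Primary 22E50, Secondary 11F27. Keywords: theta correspondence; Weil representation; double commutant; Bernstein centre.}
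\end{abstract}

\section{Introduction}

This paper is about the operators on the Weil representation which commute with one member of a dual pair of type I. We begin with the setting.

Let $F$ be a non-archimedean local field of characteristic zero, and let $E$ be $F$ or a quadratic extension of $F$. Let $W$ be a $(-\epsilon)$-hermitian and $V$ an $\epsilon$-hermitian space over $E$, where $\epsilon=\pm1$, and let $G=G(W)$ and $H=H(V)$ be their isometry groups. As usual, a symplectic group is replaced by its metaplectic cover if the other space has odd dimension. After the standard choices, $G\times H$ acts on the smooth Weil representation $\omega=\omega_{W,V}$. For an irreducible representation $\pi$ of $G$, the maximal $\pi$-isotypic quotient of $\omega$ is $\pi\boxtimes\Theta(\pi)$. The Howe duality theorem, conjectured in \cite{Howe79} and proved by Waldspurger \cite{Wa} and Gan--Takeda \cite{GT}, says that $\Theta(\pi)$ is zero or has a unique irreducible quotient.

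\bigskip

Howe duality is modelled on a double commutant theorem. In the Weyl algebra, the invariants of one member of a dual pair are generated by the Lie algebra of the other \cite{HoweRem}, and the members of a real dual pair generate mutually commutant von Neumann algebras \cite{HoweTr}. In the smooth $p$-adic theory, the natural candidate for the commutant of $H$ is the completed Hecke algebra $\widehat\He(G)$ of essentially compact distributions on $G$.

\begin{problem}\label{problem}
When is the natural map $\widehat\He(G)\to\End_H(\omega)$ an isomorphism?
\end{problem}

Equivalently, we ask when $\He(G,K)\cong\End_H(\omega^K)$ for all compact open subgroups $K\subset G$. Howe duality does not decide this, because $\omega$ is far from semisimple. The problem is basic for the functorial approach proposed by Prasad in the introduction of \cite{Pr}. He suggests using $\omega$, as a bimodule over two Hecke algebras, to embed the category of representations of the smaller group into that of the larger one. Problem \ref{problem} asks precisely whether this functor is fully faithful on finitely generated projective representations.

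Several neighbouring questions have been studied. Over finite fields, the commutant was computed in the stable range by Kriz \cite{Kriz}; there it is in general larger than the group algebra. Mesland and \c{S}eng\"un \cite{MS} realized the tempered equal rank correspondence as a Morita equivalence of $C^*$-algebras. For $p$-adic pairs of type II, Moss and Trias \cite{MT} compared the actions of the two Bernstein centres on $\omega$, and Chen, Li, Long, Tang and Zou \cite{CLLTZ} showed that $\omega$ is projective only when the pair is almost in the stable range. Irreducibility of $\Theta(\pi)$ for large classes of $\pi$ was proved by Chen--Zou \cite{CZ} and Hanzer \cite{Ha}. We know of no earlier determination of $\End_H(\omega)$ for non-compact $p$-adic pairs of type I of general rank.

\bigskip

We solve Problem \ref{problem} block by block. To a Bernstein block of $G$ we attach an integer $d$, its \emph{defect}, which is read off from the first occurrence of a cuspidal representation. Theorem \ref{main} says that the map is an isomorphism on the block if and only if either $d\ge1$, or $d=0$ and the block involves no unramified twist of the splitting character. For example, let $G=\Sp(2n)$ with $n\geq 1$, let $I$ be an Iwahori subgroup and let $V$ be split of even dimension. Then $\He(G,I)\cong\End_H(\omega^I)$ if and only if $\dim V\ge 2n+2$.

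Put $N(W)=\dim W+1$ if $W$ is symplectic and $N(W)=\dim W$ otherwise, and define $N(V)$ in the same way. The criterion has the following uniform consequence.

\begin{thm}\label{range}
If $N(V)\ge N(W)+1+\sqrt{4N(W)+1}$, then $\widehat\He(G)\to\End_H(\omega)$ is an isomorphism.
\end{thm}

For comparison, the stable range requires $\dim V\ge 2\dim W$. We show at the end of the paper that the bound is optimal, up to one step in the Witt tower, for infinitely many $W$.

The proof requires control of the subrepresentations of $\omega$, whereas theta lifting is concerned with its quotients. This gives a second result, valid for all $W$ and $V$. It is an analogue of the results of Chan \cite{Chan} on restriction from $\GL_{n+1}$ to $\GL_n$.

\begin{thm}\label{socle}
\begin{enumerate}
\item[(i)] An irreducible representation $\pi$ of $G$ embeds in $\omega$ if and only if either $\pi$ is cuspidal with $\Theta(\pi)\ne0$, or $\pi=\Theta(\sigma)$ for an irreducible cuspidal representation $\sigma$ of $H$.
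\item[(ii)] For every non-zero Bernstein component $\omega_\s$ of $\omega$, the ring $\End_{G\times H}(\omega_\s)$ is an integral domain. In particular, $\omega_\s$ is an indecomposable representation of $G\times H$.
\end{enumerate}
\end{thm}

\bigskip

The idea of the proof is as follows. We first show that, when $d\ge 0$, a Bernstein component of $\omega$ embeds in a representation induced from the regular representation of a general linear group. An $H$-endomorphism $T$ is then determined by its action on a Zariski dense set of irreducible representations of $G$. Next we apply a Jacquet functor for $H$. The bottom layer of Kudla's filtration is a projective generator for $G$, and Theorem \ref{socle}(i) for a smaller dual pair forces $T$ to preserve it. Since a generator has the double centralizer property, $T$ comes from $G$. In the remaining case of defect zero, the conservation relation provides a divisor of representations which generically do not occur in $\omega$. We use it to construct an endomorphism with a pole along this divisor.

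We do not treat quaternionic pairs or pairs of type II. For $d<0$ we prove that the map is not injective, but we do not describe its image.

\section{Preliminaries}

We gather the notation and the known results used in the proof. Representations are smooth and complex, and those of metaplectic groups are genuine. Everything is symmetric in $G$ and $H$.

\begin{enumerate}
\item We write $W^{(j)}$ for the space obtained from $W$ by adding $j$ hyperbolic planes (removing $-j$ of them if $j<0$). The additive character and the splitting characters $\chi_V,\chi_W$ are fixed as in \cite[\S2]{AG} and are constant along Witt towers. The representation $\omega$ is unitary.

\item We put $\GL_a=\GL_a(E)$. Let $\varpi$, $q$ and $|\cdot|$ be a uniformizer, the residue cardinality and the absolute value of $E$. A \emph{real power} is a character $|\cdot|^u$ of $\GL_1$ with $u$ real. For a representation $\tau$ of $\GL_a$, we write $\tau^\dagger$ for the Galois conjugate of its contragredient.

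\item Let $P_a\subset G$ and $Q_a\subset H$ be the stabilizers of $a$-dimensional isotropic subspaces. We absorb the splitting characters into the notation: $\tau\rtimes\pi$ is the representation of $G$ obtained by normalized induction from $\tau\chi_V\boxtimes\pi$, with the usual genuine twist in the metaplectic case. The left and right adjoints of this functor are the Jacquet functors $R_a$ and $\overline R_a$. For $H$ we use $\chi_W$ and write $R'_a$ for the left adjoint.

\item A representation is \emph{cuspidal} if all $R_a$, $a\ge1$, vanish on it; thus the split group $\mathrm O(2)$ has no such representations. An irreducible cuspidal representation $\pi_0$ is projective and injective, and we put $M[\pi_0]=\Hom(\pi_0,M)$.

Every irreducible representation of $G$ embeds in some $\rho_1\times\cdots\times\rho_k\rtimes\pi_0$, where the $\rho_i$ and $\pi_0$ are irreducible and cuspidal, $\pi_0$ is a representation of $G(W_0)$, and $W=W_0^{(r)}$. The cuspidal support $(\rho_1,\dots,\rho_k;\pi_0)$ is unique up to permutations and replacements $\rho_i\mapsto\rho_i^\dagger$. Allowing also unramified twists of the $\rho_i$ gives an inertial class, or block, $\s=[\rho_1,\dots,\rho_k;\pi_0]$. Every representation decomposes as $M=\bigoplus_\s M_\s$. We write $M_{\pi_0}$ for the sum of the $M_\s$ with last entry $\pi_0$. If $M=M_{\pi_0}\ne0$, then $R_r(M)[\pi_0]$ and $\overline R_r(M)[\pi_0]$ are non-zero. Consequently, the adjunction map
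\begin{equation}\label{unit}
M_{\pi_0}\longrightarrow R_r(M)[\pi_0]\rtimes\pi_0
\end{equation}
is injective.

\item The cuspidal supports in $\s$ form an irreducible affine variety $\Omega_\s$, a finite quotient of a torus. The ring $Z_\s=\C[\Omega_\s]$ acts centrally on the block, compatibly with induction and Jacquet functors. There are arbitrarily small $K$ for which $M\mapsto M^K$ is an equivalence from the block to the category of $\He(G,K)_\s$-modules, and this algebra is finite over $Z_\s$. The representation induced from the universal unramified twist of a cuspidal datum, with coefficients in a ring of Laurent polynomials, is finitely generated and projective.

These facts and second adjointness are due to Bernstein \cite{BD,Re}. For covering groups see also \cite{FP}. For orthogonal groups they follow from the special orthogonal case by restriction and induction.

\item Let $\He$ be the Hecke algebra of $G$ and $e_K$ the idempotent of $K$. Then $\widehat\He(G)=\varprojlim_K\He e_K=\prod_\s\widehat\He(G)_\s$. This algebra acts on every smooth representation.

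\item Let $\Sc_a=C_c^\infty(\GL_a)$ be the two-sided regular representation, normalized so that its maximal $\tau$-isotypic quotient for one factor is $\tau\boxtimes\tau^\dagger$. Put $Y=\Sc_r\rtimes\pi_0$. By second adjointness and item 4, $Y_\s$ is a projective generator of every block $\s$ with last entry $\pi_0$.

\item Put $l(W,V)=N(W)-N(V)$. For irreducible $\pi$, let $l(\pi)$ be the largest value of $l(W,V)$, with $V$ in the given tower, for which $\Theta(\pi)\neq0$. If $G$ is not orthogonal, let $\omega^\sharp$ denote the Weil representations for the companion tower, with the same splitting characters. If $G$ is orthogonal, let $\omega^\sharp=\omega\otimes\det$. Define $l^\sharp(\pi)$ using $\omega^\sharp$. The conservation relation \cite{KR,SZ} states that
\begin{equation}\label{cons}
l(\pi)+l^\sharp(\pi)=-2 .
\end{equation}
\end{enumerate}

The next two results are due to Kudla \cite{Ku}; see \cite[Ch.~3]{MVW} and \cite[\S5]{AG}. They hold equally for $\omega^\sharp$.

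\begin{prop}\label{filtration}
The Jacquet module $R_b(\omega_{W,V})$ has a filtration with layers $J^0,\dots,J^b$, where $J^0$ is a quotient, $J^b$ is a subrepresentation, and
\[
J^a=\Ind\bigl(|\det|^{\lambda_a}\boxtimes\Sc_a\boxtimes\omega_{W^{(-b)},V^{(-a)}}\bigr).
\]
Here $|\det|^{\lambda_a}$ is a character of $\GL_{b-a}$ with $\lambda_a$ real, and the induction is from $\GL_{b-a}\times\GL_a$ to $\GL_b$ and from $Q_a$ to $H$. The layer is zero if $a$ exceeds the Witt index of $V$.
\end{prop}

We write $J'^a$ for the layers of the analogous filtration of $R'_b(\omega)$.

\begin{prop}\label{cusp}
Let $\pi_0$ be an irreducible cuspidal representation of $G(W_0)$, and let $V_0$ be its first occurrence in the tower of $V$. Put $\eta_j=\omega_{W_0,V_0^{(j)}}[\pi_0]$. For $j\ge0$, the representation $\eta_j$ is irreducible. For $j\ge1$, it embeds in $|\cdot|^u\rtimes\eta_{j-1}$ for some real $u$. The representation $\sigma_0=\eta_0$ is cuspidal, its first occurrence is $W_0$, and its lift to $W_0$ is $\pi_0$.
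\end{prop}

Each $\eta_j$ is unitary, since $\pi_0\boxtimes\eta_j$ is a summand of a Weil representation.

\begin{defn}
Write $W=W_0^{(r)}$ and $V=V_0^{(r')}$, where $r'$ may be negative. The \emph{defect} of a block with last entry $\pi_0$ is
\[
d=r'-r=\tfrac12\bigl(l(\pi_0)-l(W,V)\bigr).
\]
We put $\omega(r,r')=(\omega_{W,V})_{\pi_0}$.
\end{defn}

The layers of $R_r(\omega)[\pi_0]$ are
\begin{equation}\label{layers}
J^a[\pi_0]=\Ind\bigl(|\det|^{\lambda_a}\boxtimes\Sc_a\boxtimes\eta_{r'-a}\bigr),\qquad 0\le a\le r .
\end{equation}
By \eqref{unit}, it follows that $\omega(r,r')=0$ if $r'<0$, and that $\omega(r,r')\subset\omega_{\sigma_0}$ if $r'\ge0$. By symmetry,
\begin{equation}\label{sym}
\omega(r,r')=\omega_{\sigma_0}\qquad(r'\ge0).
\end{equation}

\smallskip

We call a representation $\tau=\rho_1\times\cdots\times\rho_k$ of $\GL_r$ \emph{good} if the $\rho_i$ are unitary and cuspidal and none of them is the trivial character of $\GL_1$. Such a $\tau$ is irreducible and unitary, so $\tau\rtimes\pi_0$ is semisimple. We also call the constituents of $\tau\rtimes\pi_0$, and their cuspidal supports, good. The good points are Zariski dense in $\Omega_\s$. If $\pi$ is good, so are all constituents of $\overline R_r(\pi)[\pi_0]$.

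\begin{lem}\label{separation}
Let $M$ be a representation in the block $\s$ such that the $G$-maps $M\to Y$ have zero common kernel, and let $0\neq v\in M$. There is a non-empty open set $U\subset\Omega_\s$ such that, for every good $x\in U$, some $G$-map from $M$ to an irreducible representation with support $x$ does not kill $v$. In particular, $M$ is torsion-free over $Z_\s$.
\end{lem}

\begin{proof}
We may assume that $M=Y_\s$. Evaluating $v$ at a suitable point of $G$, applying a linear form on $\pi_0$ and projecting to a block of $\GL_r$, we obtain a non-zero $\phi\in\Sc_r$. Let $\tau_z$ be the family of representations in that block which are induced from cuspidal ones, with $z$ running over a torus. The function $z\mapsto\tau_z(\phi)$ is polynomial and not identically zero. Away from its zeros, some map $\Sc_r\to\tau_z$ does not kill $\phi$, so the induced map $Y\to\tau_z\rtimes\pi_0$ does not kill $v$. The target is semisimple if $\tau_z$ is good. Since the torus maps finitely onto $\Omega_\s$, the first claim follows. An element of $Z_\s$ which kills $v$ vanishes at the good points of $U$, so it is zero.
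\end{proof}

Finally, we introduce an element of the Bernstein centre of $\GL_r$, similar to an inverse Godement--Jacquet $L$-factor. Choose a finite set $\Sigma$ of real numbers such that every character $|\det|^{\lambda_a}$, $a<r$, in the filtrations of $R_r(\omega)$ and $R'_r(\omega)$ has some $|\cdot|^u$, $u\in\Sigma$, in its cuspidal support. Put
\[
g(\rho_1,\dots,\rho_k)=\prod_{u\in\Sigma}\ \prod_i\bigl(1-q^{-u}\rho_i(\varpi)^{-1}\bigr)^r,
\]
where $i$ runs over the indices for which $\rho_i$ is an unramified character of $\GL_1$. Put also $g^\dagger(\tau)=g(\tau^\dagger)$.

\begin{lem}\label{glemma}
\begin{enumerate}
\item[(i)] We have $gR_r(\omega)\subset J^r$ and $gR'_r(\omega)\subset J'^r$.
\item[(ii)] If $\tau$ is good, then $g(\tau)\ne0$ and $g^\dagger(\tau)\neq0$.
\item[(iii)] For a compact open subgroup $K_1\subset\GL_r$, the function $g*e_{K_1}-e_{K_1}$ is supported where $|\det|>1$.
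\end{enumerate}
\end{lem}

\begin{proof}
The element $g$ is the $r$-th power of an element which kills each of the $r$ layers with $a<r$. This gives (i), and (ii) is clear. On each block, $g-1$ is a finite sum of central elements $z$ satisfying $z(\tau|\det|^u)=q^{ju}z(\tau)$ for some $j\ge1$. For such $z$, the functions $|\det|^u(z*e_{K_1})$ and $q^{ju}(z*e_{K_1})$ act in the same way on every irreducible representation. Hence they are equal, and $z*e_{K_1}$ is supported where $|\det|=q^j$. This gives (iii).
\end{proof}

\section{The main result}

Let $\s=[\rho_1,\dots,\rho_k;\pi_0]$ be a block of $G$ of defect $d$, and let
\[
\alpha_\s:\widehat\He(G)_\s\longrightarrow\End_H(\omega_\s)
\]
be the natural map.

\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] If $d<0$, then $\alpha_\s$ is not injective.
\item[(ii)] If $d\ge1$, or if $d=0$ and no $\rho_i$ is an unramified character of $\GL_1$, then $\alpha_\s$ is an isomorphism.
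\item[(iii)] If $d=0$ and some $\rho_i$ is an unramified character of $\GL_1$, then $\alpha_\s$ is injective but not surjective.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $d<0$. Then $J^r[\pi_0]=0$ by \eqref{layers}, so $g$ kills $R_r(\omega)[\pi_0]$. The product $gg^\dagger$ defines a non-zero element of $Z_\s$, which kills $\omega_\s$ by \eqref{unit}. This proves (i).

Suppose that $d\ge0$. Put $L=R'_r(\omega_\s)$, a representation of $G\times\GL_r\times H(V_0^{(d)})$. The bottom layer of its filtration is
\begin{equation}\label{X}
X=(J'^r)_\s=Y_\s\boxtimes\eta_d .
\end{equation}
As a representation of $G$, this is a projective generator of the block and a subquotient of $\omega_\s$. Hence $\alpha_\s$ is injective.

It remains to decide surjectivity. We do this in three steps. Proposition \ref{embedding} embeds $\omega(r,r')$ in an induced representation, Proposition \ref{onto} proves surjectivity in case (ii), and Proposition \ref{notonto} disproves it in case (iii).
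\end{proof}

\begin{prop}\label{embedding}
If $d\ge0$, there is a $G\times H$-equivariant embedding
\[
\omega(r,r')\hookrightarrow\mathbf I:=\Ind_{P_r\times Q_r}^{G\times H}\bigl(\Sc_r\boxtimes\pi_0\boxtimes\eta_d\bigr).
\]
\end{prop}

\begin{proof}
Put $R=R_r(\omega)[\pi_0]$. We have $\mathbf I=J^r[\pi_0]\rtimes\pi_0$ and $gR\subset J^r[\pi_0]$. By \eqref{unit}, it is enough to prove that $g$ is injective on $R$.

We use the description of the Jacquet module which underlies Kudla's filtration \cite[Ch.~3]{MVW}. Let $\Lambda\subset W$ be the isotropic subspace stabilized by $P_r$. The mixed model realizes $\omega$ on $C_c^\infty(\Hom(\Lambda,V),\omega_{W_0,V})$. The group $G(W_0)$ acts on the values, and $\gamma\in\GL_r$ acts by $(\gamma\phi)(x)=c(\gamma)\phi(x\gamma)$ for a character $c$.

The unipotent radical of $P_r$ acts pointwise. Its coinvariants at $x$ vanish unless the subspace $U=x(\Lambda)$ is isotropic, in which case we call $x$ isotropic. They are then the coinvariants of $\omega_{W_0,V}$ under the subgroup $U\otimes W_0$ of the Heisenberg group, namely the quotient
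\[
p_U:\omega_{W_0,V}\twoheadrightarrow\omega_{W_0,U^\perp/U}.
\]
These maps are $G(W_0)$-equivariant, are permuted by $H$, and satisfy $p_{U'}=p_{U'/U}\circ p_U$ for $U\subset U'$. Thus an element of $R$ is represented by a function $\phi\in C_c^\infty(\Hom(\Lambda,V),\eta_{r'})$, and it is zero if and only if
\[
\bar\phi(x):=p_{x(\Lambda)}\phi(x)\in\eta_{r'-\operatorname{rank}x}
\]
vanishes for every isotropic $x$.

\smallskip
\noindent 1. We claim that if $\bar\phi$ vanishes at all injective isotropic maps, then it vanishes identically. Let $x$ be isotropic of rank $a<r$, with image $U$. Let $U'\supset U$ be an isotropic subspace of dimension $r$; such subspaces exist because $r\le r'$. Choose $y:\Lambda\to U'$ which maps $\ker x$ isomorphically onto a complement of $U$. For small $t\in F^\times$, the map $x+ty$ is injective with image $U'$, and $\phi(x+ty)=\phi(x)$. Therefore $p_{U'/U}\bar\phi(x)=0$ for every such $U'$.

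The common kernel of the maps $p_{U'/U}$ on $\eta_{r'-a}$ is stable under $H(U^\perp/U)$. It is a proper subspace, since each of these maps is onto $\eta_d\ne0$. As $\eta_{r'-a}$ is irreducible, the common kernel is zero, and $\bar\phi(x)=0$.

\smallskip
\noindent 2. Suppose that $\phi$ is non-zero in $R$. By step 1, there is an injective isotropic $x$ with $\bar\phi(x)\neq0$. Since $x$ is injective and $\phi$ has compact support, the set of $\gamma\in\GL_r$ with $\bar\phi(x\gamma)\ne0$ is bounded in $\End(\Lambda)$. So $|\det|$ attains a maximum on this set. Replacing $x$ by a translate, we may assume that $\bar\phi(x)\ne0$ and that $\bar\phi(x\gamma)=0$ whenever $|\det\gamma|>1$. Lemma \ref{glemma}(iii) now gives $\overline{g\phi}(x)=\bar\phi(x)\ne0$.
\end{proof}

\begin{cor}\label{pure}
\begin{enumerate}
\item[(i)] If $r,r'\ge1$, then $\omega(r,r')$ has no irreducible subrepresentation, either for $G$ or for $H$.
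\item[(ii)] If $\omega_\s\ne0$, there is a block $\ft$ of $H$ with $\omega_\s=\omega_\ft$.
\item[(iii)] If $d\ge0$, then Lemma \ref{separation} applies to $\omega_\s$. Moreover, $\omega_\s^{K\times K'}$ is finitely generated over $Z_\s$ for all compact open subgroups $K\subset G$ and $K'\subset H$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{sym} we may exchange $G$ and $H$, so we assume that $d\ge0$. By evaluation at points, the $G$-maps $\mathbf I\to\Sc_r\rtimes\pi_0$ have zero common kernel, and so do the $H$-maps $\mathbf I\to\Sc_r\rtimes\eta_d$.

An irreducible subrepresentation in (i) would therefore give, by Frobenius reciprocity, a non-zero $\GL_r$-subrepresentation of $\Sc_r$ of finite length. The scalar matrix $\varpi$ would satisfy a polynomial equation on it. This is impossible for compactly supported functions when $r\ge1$.

As a representation of $H$, the space $\mathbf I_\s$ lies in the block $[\rho_1^\dagger,\dots,\rho_k^\dagger,1,\dots,1;\sigma_0]$, with $d$ additional trivial characters. This block determines $\s$, which proves (ii). The first claim in (iii) has been shown above. The second holds for $\mathbf I_\s$ by item 5 of Section 2, applied to $\GL_r$, and so it holds for $\omega_\s$.
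\end{proof}

In the next lemma we deduce irreducibility of a big theta lift from unitarity and Howe duality. This device is used for tempered representations in \cite[Corollary 3.9]{Ha}.

\begin{lem}\label{Tpi}
Let $d\ge0$, let $T\in\End_H(\omega_\s)$, and let $\pi$ be a good representation in $\s$. There is a linear operator $T_\pi$ on $\pi$ such that $\lambda T=T_\pi\lambda$ for all $\lambda\in\Hom_G(\omega_\s,\pi)$.
\end{lem}

\begin{proof}
We may assume that $\Theta(\pi)\ne0$. Embed $\pi$ in $\tau\rtimes\pi_0$ with $\tau$ good. Frobenius reciprocity and Lemma \ref{glemma}(i),(ii) give $H$-equivariant injections
\[
\Theta(\pi)^*\hookrightarrow\Hom_{\GL_r}\bigl(R_r(\omega)[\pi_0],\tau\bigr)\hookrightarrow\Hom_{\GL_r}\bigl(J^r[\pi_0],\tau\bigr)=(\tau^\dagger\rtimes\eta_d)^*,
\]
where $*$ denotes the linear dual. Thus $\Theta(\pi)$ is a quotient of the unitary representation $\tau^\dagger\rtimes\eta_d$. It is therefore semisimple, and it is irreducible by Howe duality. Call it $\sigma$.

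Now $\sigma$ embeds in $\tau^\dagger\rtimes\eta_d$, and it is a quotient only of the summand $\omega(r,r')$ of $\omega$, by \eqref{sym}. The same argument with $R'_r$ gives
\[
\Theta(\sigma)^*\hookrightarrow\Hom_{\GL_r\times H(V_0^{(d)})}\bigl(Y\boxtimes\eta_d,\ \tau^\dagger\boxtimes\eta_d\bigr)=(\tau\rtimes\pi_0)^* .
\]
Hence $\Theta(\sigma)$ is irreducible too, and $\Theta(\sigma)=\pi$.

It follows that $\pi\boxtimes\sigma$ is both the maximal $\pi$-isotypic and the maximal $\sigma$-isotypic quotient of $\omega_\s$. By the second property, $T$ descends to it, and by Schur's lemma it acts there as $T_\pi\otimes1$ for some $T_\pi$. By the first property, every $\lambda$ is obtained from the quotient map by applying a linear form on $\sigma$. The claim follows.
\end{proof}

\begin{prop}\label{onto}
In case (ii) of Theorem \ref{main}, the map $\alpha_\s$ is surjective.
\end{prop}

\begin{proof}
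Let $T\in\End_H(\omega_\s)$. It induces an operator on $L=R'_r(\omega_\s)$, also denoted by $T$. This operator commutes with $\GL_r\times H(V_0^{(d)})$, and hence with $g$.

\smallskip
\noindent 1. \emph{The operator $T$ preserves the subspace $X$ of \eqref{X}.} The quotient $L/X$ is filtered by the $\s$-components of
\[
\Ind\bigl(|\det|^{\lambda_a}\boxtimes\Sc_a\boxtimes\omega(r-a,d)\bigr),\qquad 0\le a<r,
\]
where the induction is to $\GL_r\times G$.

Suppose that $d\ge1$. The $H(V_0^{(d)})$-maps from such a layer to $\omega(r-a,d)$ have zero common kernel. By Corollary \ref{pure}(i), the quotient $L/X$ has no irreducible $H(V_0^{(d)})$-subrepresentation. Since $X$ is a direct sum of copies of $\eta_d$, the image of $TX$ in $L/X$ is zero.

Suppose that $d=0$. Then $\omega(r-a,0)=\Theta(\sigma_0)\boxtimes\sigma_0$, where $\Theta(\sigma_0)$ is the lift to $W_0^{(r-a)}$. By Proposition \ref{cusp}, its cuspidal support contains a real power. By our assumption on $\s$, the layers vanish, and $L=X$.

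\smallskip
\noindent 2. \emph{For every good $\pi$ in $\s$ and every $\mu\in\Hom_G(X,\pi)$, we have $\mu T=T_\pi\mu$.} By second adjointness,
\[
\Hom_G(X,\pi)=\Hom_{\GL_r}\bigl(\Sc_r\otimes\eta_d,\ \overline R_r(\pi)[\pi_0]\bigr).
\]
Under this identification, composition with $g$ becomes the action of $g^\dagger$ on $\overline R_r(\pi)[\pi_0]$. This representation has finite length and good constituents, so the action is invertible. Hence $\mu=\mu'g$ for some $\mu'\in\Hom_G(X,\pi)$. Since $gL\subset X$, the map $\mu'g$ is defined on all of $L$, which is a quotient of $\omega_\s$. Lemma \ref{Tpi} gives the claim.

\smallskip
\noindent 3. \emph{On $X$, the operator $T$ commutes with $\End_G(X)$.} For $\varphi\in\End_G(X)$ and $\mu$ as above, step 2 applied to $\mu$ and to $\mu\varphi$ gives
\[
\mu T\varphi=T_\pi\mu\varphi=\mu\varphi T .
\]
The maps $\mu$ have zero common kernel by Lemma \ref{separation}. Therefore $T\varphi=\varphi T$.

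\smallskip
\noindent 4. We conclude by the classical double centralizer argument for generators. Fix $K$, and let $e$ be the $\s$-component of $e_K$. The representation $\He e$ is finitely generated and projective. So there are $G$-maps $i:\He e\to X^n$ and $p:X^n\to\He e$ with $pi=1$. Put $a_K=pTi(e)\in\He e$.

For $v\in X^K$, let $\varphi_v:\He e\to X$ be the map $b\mapsto bv$. The components of $\varphi_vp$ lie in $\End_G(X)$, so step 3 gives
\[
a_Kv=\varphi_vp\,Ti(e)=T\varphi_vpi(e)=Tv .
\]
Every good $\pi$ in $\s$ is a quotient of $X$, so step 2 shows that $T_\pi=a_K$ on $\pi^K$. Hence, for $v\in\omega_\s^K$, every $G$-map from $\omega_\s$ to a good representation kills $Tv-a_Kv$. By Corollary \ref{pure}(iii), we get $Tv=a_Kv$.

Since $\alpha_\s$ is injective, the elements $a_K$ are compatible as $K$ shrinks. They define an element of $\widehat\He(G)_\s$ which acts as $T$.
\end{proof}

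\begin{prop}\label{notonto}
In case (iii) of Theorem \ref{main}, the map $\alpha_\s$ is not surjective.
\end{prop}

\begin{proof}
We may assume that $\rho_k$ is the trivial character of $\GL_1$. Choose $K$ as in item 5 of Section 2, and put
\[
A=\He(G,K)_\s,\qquad Z=Z_\s,\qquad M=\omega_\s^K .
\]
The algebra $A$ acts faithfully on $M$, and $M$ is torsion-free over $Z$. It is enough to find $b\in A$ and $0\ne f\in Z$ with
\begin{equation}\label{pole}
bM\subset fM,\qquad b\notin fA .
\end{equation}
Indeed, $f^{-1}b$ is then an $H$-endomorphism of $M$ which does not come from $A$. Composing it with $e_K$ gives an endomorphism of $\omega_\s$ outside the image of $\alpha_\s$.

\smallskip
\noindent 1. \emph{A representation which does not occur.} Let $\sigma_0^\sharp$ be the first lift of $\pi_0$ for $\omega^\sharp$, and let $\pi'$ be the lift of $\sigma_0^\sharp$ to $W_0^{(1)}$, again for $\omega^\sharp$. By Proposition \ref{cusp}, $\pi'$ is irreducible and embeds in $|\cdot|^u\rtimes\pi_0$ for some real $u$. By construction, $l^\sharp(\pi')\ge l^\sharp(\pi_0)+2$. So \eqref{cons} gives
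\[
l(\pi')\le l(\pi_0)-2<l\bigl(W_0^{(1)},V_0^{(1)}\bigr).
\]
Thus $\pi'$ is not a quotient of $\omega_{W_0^{(1)},V_0^{(1)}}$.

Let $B=\C[z_1^{\pm1},\dots,z_{k-1}^{\pm1}]$. Let $\tau_B$ be the representation of $\GL_{r-1}$, with coefficients in $B$, induced from the universal unramified twists of $\rho_1,\dots,\rho_{k-1}$. Put $\mathcal N=\tau_B\rtimes\pi'$. Then $\mathcal N^K$ is a free $B$-module of finite rank, on which $Z$ acts through a homomorphism $Z\to B$. Let $\fa\subset A$ be its annihilator.

\smallskip
\noindent 2. \emph{There is $\zeta\in Z$, with non-zero image in $B$, such that $\zeta M\subset\fa M$.} Choose a point of $\operatorname{Spec}B$ at which none of the twists of $\rho_1,\dots,\rho_{k-1}$ is a real power. Let $x\in\Omega_\s$ be its image. We first show that no irreducible subquotient $\pi$ of $\mathcal N$ with support $x$ is a quotient of $\omega$.

The support $x$ contains exactly one real power, which is not linked to any other entry. So in an embedding of $\pi$ into a representation induced from cuspidal ones, this entry can be moved to the last position. By Frobenius reciprocity, $R_{r-1}(\pi)$ has an irreducible quotient $\tau''\boxtimes\pi''$ such that the support of $\tau''$ contains no real power.

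By the geometric lemma, each layer of $R_{r-1}(\mathcal N)$ is of one of two kinds. Either it is $\pi'$-isotypic for $G(W_0^{(1)})$, or it is induced from a representation involving $R_1(\pi')$. In the second case, all its constituents have $|\cdot|^{\pm u}$ in their $\GL_{r-1}$-support. Therefore $\pi''=\pi'$.

If $\pi$ were a quotient of $\omega$, then $\tau''\boxtimes\pi'$ would be a quotient of $R_{r-1}(\omega)$. The layers $J^a$ with $a<r-1$ involve real powers, so the quotient map would be non-zero on $J^{r-1}$. Since $d=0$, this layer is, as a representation of $G(W_0^{(1)})$, a direct sum of copies of $\omega_{W_0^{(1)},V_0^{(1)}}$. This contradicts step 1.

By Corollary \ref{pure}(ii),(iii), there is $K'\subset H$ such that $M'=M^{K'}$ generates $M$ under $H$, and $M'$ is finitely generated over $Z$. Suppose that $M'/\fa M'$ is non-zero after localization at $x$. By Nakayama's lemma, it has a simple quotient $\pi^K$, where $\pi$ has support $x$. Then $\pi$ is a quotient of $\omega$. It is also a subquotient of $\mathcal N$, because $A/\fa$ embeds in a finite direct sum of copies of $\mathcal N^K$. We have just excluded this. Hence some $\zeta\in Z$ with $\zeta(x)\ne0$ kills $M'/\fa M'$, and so $\zeta M\subset\fa M$.

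\smallskip
\noindent 3. \emph{Construction of $b$ and $f$.} We identify right $A$-modules with representations in the contragredient block. The right module $\mathcal N^*=\Hom_B(\mathcal N^K,B)$ is killed by $\fa$, and $\zeta$ acts on it injectively. It is the space of $K$-invariants of the representation induced from the $B$-dual of $\tau_B\chi_V$ and from $\pi'^\vee$.

The representation $\pi'^\vee$ embeds in a representation induced from $\xi\boxtimes\pi_0^\vee$, for some character $\xi$ of $\GL_1$. Replace $\xi$ by its universal unramified twist, with a new variable $z$. By induction in stages, we obtain a finitely generated projective right $A$-module $\Pi$, free over $B[z^{\pm1}]$, and an embedding
\[
\mathcal N^*\hookrightarrow\Pi/(z-1)\Pi .
\]
Since $B[z^{\pm1}]$ is a finite extension of $Z$, some non-zero $f\in Z$ is divisible by $z-1$. Multiplication by $f/(z-1)$ embeds $\Pi/(z-1)\Pi$ in $\Pi/f\Pi$, which is a summand of $(A/fA)^n$ for some $n$. Thus $\mathcal N^*$ embeds in $(A/fA)^n$.

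Taking a suitable coordinate of a non-zero element of $\mathcal N^*$, we find $a\in A$ with $a\fa\subset fA$ and $\zeta a\notin fA$. The element $b=\zeta a$ satisfies
\[
bM=a\zeta M\subset a\fa M\subset fM,
\]
which is \eqref{pole}.
\end{proof}

This completes the proof of Theorem \ref{main}.

\bigskip

We now deduce the statements of the Introduction. The defect is bounded by the familiar alternation between a tower and its companion, cf.~\cite{KR}.

\begin{lem}\label{bound}
For every irreducible cuspidal representation $\pi_0$ of $G(W_0)$ and every tower,
\[
l(\pi_0)\ge-1-\sqrt{4N(W_0)+1}.
\]
\end{lem}

\begin{proof}
We argue by induction on $N(W_0)$, for all types of groups at once. The claim is clear if $l(\pi_0)\ge-2$. Otherwise $l_1=l^\sharp(\pi_0)=-2-l(\pi_0)$ is a positive integer. The first lift $\sigma$ of $\pi_0$ for $\omega^\sharp$ is cuspidal, its space has $N=N(W_0)-l_1$, and $l(\sigma)=-l_1$ by Proposition \ref{cusp}. The induction hypothesis gives
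\[
(l_1-1)^2\le4\bigl(N(W_0)-l_1\bigr)+1 .
\]
This says that $(l_1+1)^2\le4N(W_0)+1$, and $l(\pi_0)=-1-(l_1+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
The hypothesis says that $l(W,V)\le-1-\sqrt{4N(W)+1}$. By Lemma \ref{bound}, every block has $d\ge0$. If $r\ge1$, then $N(W_0)<N(W)$, so that $d\ge1$. If $r=0$, there are no $\rho_i$. Thus every block is in case (ii) of Theorem \ref{main}. By Corollary \ref{pure}(ii), we have $\End_H(\omega)=\prod_\s\End_H(\omega_\s)$, and the theorem follows.
\end{proof}

To see that the bound is essentially optimal, start with the trivial representation of $\mathrm O(0)$, for which $N=0$ and $l=-1$. Suppose that a cuspidal representation has $N=j^2$ and $l=-(2j+1)$. Its first lift is cuspidal, with $N=(j+1)^2$, and has $l^\sharp=-(2j+3)$ by \eqref{cons}. So for every $j$ there are a space $W$ with $N(W)=j^2$, a tower, and a cuspidal representation of $G(W)$ which first occurs at $N(V)=(j+1)^2$. For $j\ge2$, the map of Problem \ref{problem} is therefore not injective at $N(V)=(j+1)^2-2$, while Theorem \ref{range} applies from $N(V)=(j+1)^2+2$ on.

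\begin{proof}[Proof of Theorem \ref{socle}]
The representations listed in (i) embed in $\omega$, because cuspidal representations split off and have irreducible lifts. Conversely, suppose that $\pi$ embeds in $\omega(r,r')$. By Corollary \ref{pure}(i), either $r=0$ or $r'=0$. In the first case $\pi=\pi_0$ and $\Theta(\pi)\neq0$. In the second, $\omega(r,0)=\Theta(\sigma_0)\boxtimes\sigma_0$, so that $\pi=\Theta(\sigma_0)$.

For (ii), Corollary \ref{pure}(ii) allows us to exchange the groups and assume that $d\ge0$. Let $T\in\End_{G\times H}(\omega_\s)$. For every good $\pi$ with $\Theta(\pi)\ne0$, the operator $T_\pi$ commutes with $G$, so it is a scalar. By Corollary \ref{pure}(iii), the map $T\mapsto(T_\pi)_\pi$ is an injective ring homomorphism. In particular, the ring is commutative.

On a non-empty open subset of $\Omega_\s$, the Weyl conjugates of the cuspidal datum are pairwise non-isomorphic. At a good point of this subset, the semisimple representation $\tau\rtimes\pi_0$ has only scalar endomorphisms, by Frobenius reciprocity and the geometric lemma. So there is only one irreducible representation with that support.

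If $T\ne0$, apply Lemma \ref{separation} to a non-zero vector in the image of $T$. We find that $T_\pi\ne0$ for all good $\pi$ with support in some non-empty open set. Since $\Omega_\s$ is irreducible, a product of two non-zero endomorphisms is non-zero.
\end{proof}

Finally, we return to the functorial point of view of \cite{Pr}.

\begin{cor}
Under the hypothesis of Theorem \ref{range}, the functor $M\mapsto(\omega\otimes M)_G$ is fully faithful on the category of finitely generated projective representations of $G$.
\end{cor}

\begin{proof}
Such a representation is a summand of a finite sum of copies of $\He e_K$, for some small $K$. The functor sends $\He e_K$ to $\omega^K$. Up to the anti-involution induced by inversion on $G$, it acts on endomorphisms by the natural map $\He(G,K)\to\End_H(\omega^K)$. This map is bijective by Theorem \ref{range}.
\end{proof}

The corollary does not extend to all representations in this range. For instance, by \eqref{cons}, the functor kills the trivial representation of $\Sp(2n)$ in the tower of the four-dimensional anisotropic quadratic space, as long as $\dim V<4n+4$.

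\end{document}
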